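\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\cle}{\mathrm{CLE}}
\newcommand{\sle}{\mathrm{SLE}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title{On the Coulomb gas formula for simple conformal loop ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

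\begin{abstract}
We prove the Coulomb gas formula for the nested $\cle_\kappa$ in the plane, $\frac83<\kappa\le4$. Each loop is weighted by a cosine of the charge that it surrounds. For any number of punctures and a continuum of charges, the resulting expectation is an explicit product of powers of distances, or a Dotsenko--Fateev integral when the charges need screening. As a consequence, the height function obtained by orienting the loops with the Baxter--Kelland--Wu weights has exactly the moments of the Gaussian free field.
\end{abstract}

\maketitle

\section{Introduction}

The Coulomb gas method predicts that a critical loop model becomes a free field once its loops are oriented with suitable complex weights. Many exact predictions for the dilute $O(n)$ model rest on this hypothesis. In this paper we prove it for the conjectured scaling limit of that model, the nested conformal loop ensemble $\cle_\kappa$ with $\frac83<\kappa\le4$. The main result is a closed formula for the expectation of a product, over the loops in the plane, of weights determined by the charges that they surround.

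\subsection{Background on CLEs and topological observables}

For $\frac83<\kappa\le4$, the nested $\cle_\kappa$ is a conformally invariant random collection of disjoint simple loops \cite{SW}. It has a whole-plane version \cite{KW,MWW}. A \emph{topological observable} is the expectation of a product of loop weights which depend on the positions of the loops relative to finitely many punctures.

At $\kappa=4$ these observables are well understood. The loops, oriented by fair coins, are the level lines of a Gaussian free field (GFF), see \cite{ASW}. Following Kenyon \cite{Ken}, Dub\'edat \cite{Dub} identified products of traces of $\mathrm{SL}_2$ holonomies with isomonodromic tau-functions. Together with \cite{BC} and the crossing estimates of Bai and Wan \cite{BW}, this gave the convergence of lamination probabilities for double dimers. Convergence as curves has since been obtained in the half-plane \cite{OA1}. Bai and Wan point out that a framework of topological observables is missing for the other values of $\kappa$.

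For $\kappa<4$, exact formulas are known for a few punctures. Schramm, Sheffield and Wilson \cite{SSW} treated one point in the disk. Ang, Cai, Sun and Wu \cite{ACSW} treated three points on the sphere, confirming a prediction of \cite{IJS}. Jin, Sun and Wu \cite{JSW} recently derived two-point functions in the disk. For arbitrarily many punctures there is the physical prediction of Nienhuis \cite{Nie} and Kondev \cite{Kon}, based on the orientation trick of \cite{BKW} and the integrals of Dotsenko and Fateev \cite{DF}. In the range $4\le\kappa\le6$, a lattice route to this prediction is provided by the convergence of the six-vertex height function \cite{DKLM} and of the random-cluster loops \cite{OA2}. That route does not reach $\kappa<4$.

\subsection{The Coulomb gas formula for nested simple CLE}

Throughout the paper,
\[
t=\frac4\kappa\in[1,\tfrac32),\qquad \mu=\pi(t-1),\qquad \Delta(\theta)=\frac{\theta^2-\mu^2}{4\pi^2t}.
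\]
The loop weight of the corresponding $O(n)$ model is $n=2\cos\mu$. Take distinct punctures $z_1,\dots,z_N$ with \emph{charges} $a_1,\dots,a_N$. For $I\subseteq\{1,\dots,N\}$ put
\[
\theta_I=\mu+\sum_{i\in I}a_i,\qquad w_I=\frac{\cos\theta_I}{\cos\mu}.
\]
We call $\theta_i=\mu+a_i$ the \emph{angle} of $z_i$ and write $\Delta_i=\Delta(\theta_i)$. If a loop $\ell$ surrounds exactly the punctures indexed by $I$, its weight is $w(\ell)=w_I$. Let $\ell_i$ be the outermost loop that surrounds $z_i$ and no other puncture. Let $\CR(z,\ell)$ be the conformal radius of the interior of $\ell$ seen from $z$. Our observable is
\begin{equation}\label{eq:X}
X=\prod_{\ell\text{ surrounding at least two punctures}}w(\ell)\ \prod_{i=1}^N w(\ell_i)\,\CR(z_i,\ell_i)^{-2\Delta_i}.
\end{equation}

To state its value, set
\[
\omega(\theta)=\frac{\Gamma(1+\frac\theta{\pi t})\,\Gamma(1+\frac\mu\pi)}{\Gamma(1+\frac\theta\pi)\,\Gamma(1+\frac\mu{\pi t})},
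\qquad
\lambda=\frac{\Gamma(1/t)}{\pi t^2\,\Gamma(1-1/t)}.
\]
For an integer $k\ge0$, introduce $k$ \emph{screening charges} $a_{N+1}=\dots=a_{N+k}=2\pi$, and define
\begin{gather}
\sigma=\mu+\sum_{i=1}^Na_i+2\pi k,\qquad
\mathcal I_k(z)=\int_{\C^k}\prod_{1\le i<j\le N+k}|z_i-z_j|^{\frac{\kappa}{4\pi^2}a_ia_j}\,d^2z_{N+1}\cdots d^2z_{N+k},\label{eq:sigma}\\
J_k(z)=\frac{\lambda^k}{k!}\,\frac{\omega(\theta_1)\cdots\omega(\theta_N)}{\omega(\sigma)}\,\mathcal I_k(z).\notag
\end{gather}

\begin{theorem}\label{thm:main}
Let $\kappa\in(\frac83,4]$ and $N\ge2$. Suppose that $\theta_1,\dots,\theta_N\in(-\frac\pi2,\frac\pi2)$ and that $\sigma\in\{\mu,-\mu\}$ for some integer $k\ge0$. Then $X$ is integrable under the whole-plane nested $\cle_\kappa$, and
\[
\E[X]=J_k(z).
\]
In particular, if $a_1+\dots+a_N=0$, then
\begin{equation}\label{eq:neutral}
\E[X]=\prod_{i=1}^N\omega(\theta_i)\prod_{i<j}|z_i-z_j|^{\frac{\kappa}{4\pi^2}a_ia_j}.
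\end{equation}
\end{theorem}

\begin{remark}
\begin{itemize}
\item The condition on $\sigma$ gives weight $1$ to the loops that surround all the punctures, so \eqref{eq:X} is a finite product.
\item The factor $\CR(z_i,\ell_i)^{-2\Delta_i}$ stands for the renormalized product of the weights of the infinitely many loops inside $\ell_i$. The interval $(-\frac\pi2,\frac\pi2)$ is the one on which the corresponding one-point moment is finite, see \eqref{eq:SSW}.
\item For $\sigma=-\mu$, the function $J_k$ has the form of an electric correlation function of imaginary Liouville theory on the sphere \cite{GKR}. The theorem identifies these functions with CLE observables, and it gives the normalization $\omega$ of the fields and the coupling constant $\lambda$. At $\kappa=4$ we have $\omega\equiv1$ and $\lambda=0$.
\item The observables are abelian: they depend on which punctures a loop surrounds, and not on its homotopy class. We do not obtain individual lamination probabilities or the convergence of any lattice model, and we do not treat $\kappa>4$.
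\end{itemize}
\end{remark}

\subsection{The height function of CLE is Gaussian}

Give each loop $\ell$ of the whole-plane ensemble an orientation $\xi_\ell=\pm1$, independently, with the complex weights $e^{\pm i\mu}/(2\cos\mu)$. These weights sum to $1$, and we also write $\E$ for the joint expectation. Let $\mathbf h_\eps(x)$ be the sum of $\xi_\ell$ over the loops that surround $x$ and satisfy $\CR(x,\ell)>\eps$. Large loops cancel in a difference $\mathbf h_\eps(x)-\mathbf h_\eps(y)$, which is therefore a finite sum.

\begin{corollary}[Wick's formula]\label{cor:wick}
Let $\kappa\in(\frac83,4]$ and let $x_1,y_1,\dots,x_m,y_m\in\C$ be distinct. Then
\[
\lim_{\eps\to0}\E\Big[\prod_{j=1}^m\big(\mathbf h_\eps(x_j)-\mathbf h_\eps(y_j)\big)\Big]
=\sum_{\text{pairings}}\ \prod_{\{j,l\}}\frac{\kappa}{4\pi^2}\log\frac{|x_j-y_l|\,|y_j-x_l|}{|x_j-x_l|\,|y_j-y_l|}.
\]
The sum runs over the partitions of $\{1,\dots,m\}$ into pairs, and is zero for odd $m$.
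\end{corollary}

Thus every simple CLE, once oriented, has the moments of the GFF with covariance $-\frac\kappa{4\pi^2}\log|x-y|$.

Section \ref{sec:prelim} collects the facts on CLE and on conformal blocks that we use, and outlines the proof. Section \ref{sec:blocks} computes the observable in a simply connected domain for a dense set of parameters. Theorem \ref{thm:main} and Corollary \ref{cor:wick} are proved in Sections \ref{sec:main} and \ref{sec:wick}.

\section{Notations and Preliminaries}\label{sec:prelim}

\subsection{Loop-soup construction and pinned loops}

We write $\E_\Omega$ for the expectation under the nested $\cle_\kappa$ in a simply connected domain $\Omega\ne\C$. Outermost loops have generation $1$, and the interior $D_\ell$ of each loop carries an independent nested ensemble. We use four known facts.

\smallskip\noindent
(P1) The outermost loops are the outer boundaries of the outermost clusters of a Brownian loop soup, whose intensity is continuous and increasing in $\kappa$. Given the outermost loops that meet a half-disk at the boundary, the others form independent ensembles in the remaining components \cite{SW}. Every compact subset of the interior of an outermost loop lies in the filling of a finite subcluster \cite[Theorem 4.1]{BCL}.

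\smallskip\noindent
(P2) In the unit disk $\D$, let $g$ map $\D$ conformally onto the interior of the outermost loop around $0$, with $g(0)=0$ and $g'(0)>0$. By \cite{SSW}, $\log g'(0)$ has a density, and
\begin{equation}\label{eq:SSW}
\E\big[g'(0)^{-2\Delta(\theta)}\big]=\frac{\cos\mu}{\cos\theta},\qquad |\mathrm{Re}\,\theta|<\frac\pi2 .
\end{equation}

\noindent
(P3) In the upper half-plane $\HH$, let $B_\eps$ be the half-disk of radius $\eps$ at $0$. Let $u(\eps)$ be the probability that the outermost loop around the point $i$ meets $B_\eps$. Put $\rad(A)=\sup_{z\in A}|z|$ and $\beta=8/\kappa-1<2$. There is a measure $\mathfrak b$ on simple loops in $\HH\cup\{0\}$ pinned at $0$, with $\mathfrak b(\rad>r)=Cr^{-\beta}$, which a.e.\ avoid any given point of $\HH$ and satisfy the following as $\eps\to0$.
\begin{itemize}
\item The law of the largest outermost loop meeting $B_\eps$, divided by $u(\eps)$, converges to $\mathfrak b$.
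\item The law of the chordal $\sle_\kappa$ from $\eps$ to $0$, divided by $\eps^\beta$, converges to a positive multiple of $\mathfrak b$.
\end{itemize}
The convergence is weak on each set $\{\rad>r\}$, for the Hausdorff topology on the curves and on the regions that they enclose. Moreover, $u$ is regularly varying with index $\beta$. By the BK inequality, the probability that two outermost loops with $\rad>r$ meet $B_\eps$ is $o(u(\eps))$. See \cite[Sections 4, 6 and 9]{SW} and the summary in \cite{SWW}.

\smallskip\noindent
(P4) The ensemble in $R\D$ can be coupled with the whole-plane one as follows. With probability tending to $1$ as $R\to\infty$, the two agree inside their smallest loops surrounding a given disk, up to a conformal map that tends to the identity on this disk \cite[Theorem A.1]{MWW}.

\subsection{The observable in a simply connected domain}

For $\Omega$ containing the punctures, define $X$ by \eqref{eq:X} and put $Z_\Omega(z)=\E_\Omega[X]$. Here the angles may be complex, with $|\mathrm{Re}\,\theta_i|<\frac\pi2$. Let $R_i^j$ be the conformal radius at $z_i$ of the loop of generation $j$ around $z_i$, with $R_i^0=\CR(z_i,\Omega)$. Let $\tau$ be the first generation in which the $N$ loops around the punctures are distinct.

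\begin{lemma}\label{lm:moments}
\textup{(a)} For every $s>0$ we have $\PP[\tau>j]\le Cs^j$. Here $C$ depends only on $s$, $N$ and a lower bound for the hyperbolic distances between the punctures.

\textup{(b)} For $0\le y<2\Delta(\frac\pi2)$ we have $\E\prod_i(R_i^j\wedge1)^{-y}\le C^j\prod_i(R_i^0\wedge1)^{-y}$. Here $C$ does not depend on $\Omega$, and is locally uniform in $\kappa$, $y$ and the punctures.
\end{lemma}

\begin{proof}
(a) Map $\Omega$ to $\D$ so that $z_1=0$ and $|z_2|=\delta$. Suppose that the outermost loop around $z_1$ surrounds $z_2$. By the Schwarz lemma, uniformizing its interior multiplies $\delta$ by at least $1/\varrho$, where $\varrho=\sup|g|<1$. So the first $j$ loops around $z_1$ all surround $z_2$ with probability at most
\[
\PP[\varrho_1\cdots\varrho_j>\delta]\le\delta^{-p}\,\E[\varrho^p]^j ,
\]
where the $\varrho_l$ are independent copies of $\varrho$. As $p\to\infty$ we have $\E[\varrho^p]\to0$, uniformly in $\kappa$ by the monotonicity in (P1). Sum over the pairs of punctures.

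(b) Choose disjoint disks in $\Omega$ centered at the punctures, with radii comparable to $R_i^0\wedge1$. The loop soups in these disks are independent. The outermost loop around $z_i$ for the soup in its disk lies inside the one for $\Omega$. The case $j=1$ thus follows from \eqref{eq:SSW}, and we iterate over generations.
\end{proof}

Apply H\"older's inequality on each event $\{\tau=j\}$. It shows that, for any $A\ge1$ and any $y$ as in (b),
\begin{equation}\label{eq:Y}
Y=A^\tau\prod_i(R_i^\tau\wedge1)^{-y}\ \text{ belongs to }L^p\text{ for some }p>1 .
\end{equation}
For $N\ge2$ the radii $\CR(z_i,\ell_i)$ are bounded above by Koebe's theorem. Hence $|X|\le CY$ for suitable $A$ and $y$, locally uniformly in the parameters.

Let $X_j$ be the product of $w(\ell)$ over all loops of generation at most $j$, multiplied by $\prod_i(R_i^j)^{-2\Delta_i}$. By \eqref{eq:SSW}, $X_j$ and $X$ have the same expectation on $\{\tau\le j\}$. By Lemma \ref{lm:moments}, the complementary event contributes $o(1)$. Therefore
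\begin{equation}\label{eq:Xj}
Z_\Omega(z)=\lim_{j\to\infty}\E_\Omega[X_j].
\end{equation}
In particular, adding a puncture of charge $0$ does not change $Z_\Omega$.

\begin{lemma}\label{lm:cont}
Let $\kappa_m\uparrow\kappa$, and let the punctures in $\D$ and their angles converge. Then the ensembles can be coupled so that $X$ and $g$ converge almost surely.
\end{lemma}

\begin{proof}
Couple the soups monotonically. A finite subcluster of the limiting soup is present for all large $m$. By (P1), the interior of the outermost loop around a given point increases to its limiting version. So the partition of the punctures by outermost loops is eventually constant, and the uniformizing maps of these loops converge. Map each interior to $\D$ and repeat with independent soups, up to generation $\tau$.
\end{proof}

\subsection{Conformal blocks}\label{sec:cft}

In this subsection and in Section \ref{sec:blocks}, $t$ is irrational. A \emph{label} is a pair $(r,s)$ of positive integers. Its angle is $\theta_{r,s}=\pi(rt-s)$, so its charge is $\pi t(r-1)-\pi(s-1)$. Let $M_{r,s}$ be the irreducible Virasoro module of central charge $13-6t-6/t$ and lowest weight $\Delta_{r,s}=\Delta(\theta_{r,s})$. We write $h=\Delta_{2,1}=\frac{6-\kappa}{2\kappa}$. Note that $\Delta_{1,1}=0$ and that $\Delta_{r,1}$ increases with $r$.

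By \cite{CJORY}, the $M_{r,s}$ are the simple objects of a semisimple ribbon category. They are self-dual, the unit is $M_{1,1}$, the twist is $e^{2\pi i\Delta_{r,s}}$, and
\begin{equation}\label{eq:fusion}
M_{r,s}\boxtimes M_{r',s'}=\bigoplus_{0\le i<r\wedge r'}\ \bigoplus_{0\le j<s\wedge s'}M_{r+r'-1-2i,\ s+s'-1-2j}.
\end{equation}
The $M_{r,1}$ span a Temperley--Lieb category with loop value $-2\cos\pi t$, and the $M_{1,s}$ span one with loop value $-2\cos(\pi/t)$, see also \cite{KK}. Put
\[
d_r=\dim M_{r,1}=(-1)^{r-1}\frac{\sin\pi rt}{\sin\pi t}\neq0 .
\]
A ring colored $M_{2,1}$ around a strand of angle $\theta=\theta_{r,s}$ acts as $d_2$ times the scalar
\begin{equation}\label{eq:ring}
\sum_\pm\frac{d_{r\pm1}}{d_2d_r}\,e^{2\pi i(\Delta_{r\pm1,s}-\Delta_{r,s}-h)}
=e^{-i\mu}\sum_\pm\frac{e^{\pm i\theta}\sin(\theta\pm\pi t)}{2\cos\pi t\,\sin\theta}=\frac{\cos\theta}{\cos\mu}.
\end{equation}

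We use the graphical description of genus zero conformal blocks \cite{BK}, in the following form.

\smallskip\noindent
(B1) Let $T$ be a colored ribbon graph in a ball, ending with simple colors at distinct points $u_1,\dots,u_m$ of the boundary sphere $\widehat\C$. It defines a number $\Phi(T)$, the value of its conformal block on the lowest weight vectors. This number depends linearly on the morphism represented by $T$. When the points move and $T$ is dragged along, $\Phi$ is holomorphic. It is M\"obius covariant, with weight at $u_j$ the lowest weight $\Delta^{(j)}$ of the color. A nonzero three-point vertex has a nonzero block. If $u_1$ has color $M_{2,1}$, then
\begin{equation}\label{eq:BPZ}
\frac1t\,\partial_1^2\Phi+\sum_{j\ge2}\Big(\frac{\partial_j}{u_j-u_1}-\frac{\Delta^{(j)}}{(u_j-u_1)^2}\Big)\Phi=0 .
\end{equation}
For the color $M_{1,2}$, the same equation holds with $t$ in place of $1/t$.

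\smallskip\noindent
(B2) Let the sphere be obtained from a stable tree of spheres by plumbing, $\zeta_e\zeta_e'=q_e$ in M\"obius coordinates. Span the necks $e$ by disjoint disks in the ball. By semisimplicity, $T$ is a sum of graphs that cross each disk in a single strand of a simple color, of lowest weight $\Delta_e$ say. For such a graph, in the local coordinates inherited from the spheres of the tree,
\[
\Phi(T)=\prod_eq_e^{\Delta_e}\times(\text{a function holomorphic near }q=0).
\]
At $q_e=0$ this function factors into the blocks of the two pieces obtained by cutting at $e$. A strand colored $M_{1,1}$ may be erased. In that case there is no term of order one in $q_e$, since $M_{1,1}$ has no vector of weight one.

For a chain of three-pointed spheres, (B2) is the absolute convergence of products of intertwining operators \cite{Hua,CJORY}; see also \cite{Mor}. The general case follows. Indeed, $\Phi\prod q_e^{-\Delta_e}$ is single-valued near the given boundary point of $\overline{\mathcal M}_{0,m}$, since the monodromy at $q_e=0$ is the twist. Every boundary divisor contains a chain and has connected smooth part. By the identity theorem, the negative Laurent coefficients in $q_e$ vanish along this smooth part, and the coefficients of order $0$ and $1$ are as stated. Hartogs' theorem removes the remaining set of codimension two.

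\smallskip\noindent
(B3) Give $z_i$ the label $(r_i,s_i)$, with $s_i>k$ and $N\ge2$. Put $r=1+\sum(r_i-1)$ and $S=1+\sum(s_i-1)-2k$. Consider the integrals, in the $k$ screening variables, of
\[
\prod_{i<j\le N+k}(z_i-z_j)^{\frac\kappa{8\pi^2}a_ia_j}
\]
over compact twisted cycles. These periods are blocks with colors $M_{r_i,s_i}$ at $z_i$ and $M_{r,S}$ at $\infty$. This is the free field realization \cite{DF,TK,Fel}. When $\mathcal I_k$ converges, it is a sesquilinear combination of the periods, by the twisted period relation \cite{HY,MY}.

That relation requires non-resonance, which holds here. Let $j\le k$ screening variables collide with each other ($j\ge2$), with $z_i$, or with $\infty$. Modulo integers, the total exponents are $j(j-1)/t$, $j(j-s_i)/t$ and $\pm j(j+S)/t$, and all three are irrational.

\smallskip
Finally we record the power counting for $\mathcal I_k$. Bound the distance between two screening variables by twice the larger of their distances to a given point, and decompose into dyadic scales. Then $j$ variables at distance $\rho$ from a charge of angle $\theta$ contribute $\rho^{2\Delta(\theta+2\pi j)-2\Delta(\theta)}$, and $j$ variables at distance $1/\rho$ from the origin contribute $\rho^{2\Delta(\sigma-2\pi j)-2\Delta(\sigma)}$. These costs multiply over scales. Hence, for every $t\in[1,\frac32)$, the integral converges locally uniformly when $\mathrm{Re}\,\theta_i>-\pi$ and $\mathrm{Re}\,\sigma<\pi$.

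\subsection{Outline of the proof}

As in \cite{SSW,Dub}, we compare the observable with a martingale. Martingales for $\sle_\kappa$ come from the null vector equation \eqref{eq:BPZ}, as observed in \cite{BB}. A direct attempt with the right-hand side of \eqref{eq:neutral} fails, because an exploration creates a boundary and $Z_\Omega$ is not a product of powers of distances.

For angles given by labels, however, we can write down a conformal block $F_\Omega$ which turns out to equal $Z_\Omega$. It contains a projector which makes it single-valued, and on which an $\sle$ loop acts by the scalar $w_I$. The equality $F_\Omega=Z_\Omega$ follows from a maximum principle when all $\Delta_i\le0$. Sending the boundary to infinity then leaves only the Dotsenko--Fateev integral, whose constant we find by Teschner's method \cite{Tes}.

For irrational $\kappa<4$ these angles are dense in $(-\mu,\mu)$. The use of such a density is familiar in the bootstrap literature \cite{RS}. A renewal formula shows that the infinite volume limit is continuous in all parameters and analytic in the charges, and this gives the theorem.

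\section{Conformal Blocks and Loop Weights}\label{sec:blocks}

In this section each puncture $z_i$ has a label $(r_i,s_i)$, and $\theta_i=\theta_{r_i,s_i}$.

\subsection{The functions $F$ and $G$}

For a set $I$ of punctures, put $M_I=\boxtimes_{i\in I}M_{r_i,s_i}$ and $r_I=1+\sum_{i\in I}(r_i-1)$. Let $\Pi_I$ be $d_{r_I}^{-1}\prod_{i\in I}d_{r_i}$ times the projection of $M_I$ onto the sum of its summands with first label $r_I$. By \eqref{eq:fusion}, these summands have angles $\theta_I+2\pi j$ with $j\ge0$. So by \eqref{eq:ring}, a ring around $M_I$ acts on them as $d_2w_I$.

For disjoint $I,I'$ and endomorphisms $A,A'$ of $M_I,M_{I'}$, the categorical trace satisfies
\begin{equation}\label{eq:trace}
\Tr\big(\Pi_{I\cup I'}(A\boxtimes A')\big)=\Tr(\Pi_IA)\,\Tr(\Pi_{I'}A').
\end{equation}
It suffices to check this when $A$ and $A'$ project onto simple summands $M_{r,s}$ and $M_{r',s'}$. Both sides vanish unless $r=r_I$ and $r'=r_{I'}$. In that case both equal $\dim M_{1,s}\,\dim M_{1,s'}\prod_{i\in I\cup I'}d_{r_i}$, by \eqref{eq:fusion}.

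Regard $\Omega\times[0,1]$, with $\partial\Omega\times[0,1]$ collapsed to $\partial\Omega$, as a ball bounded by the double of $\Omega$. Join each $z_i$ to its mirror image by a vertical strand colored $M_{r_i,s_i}$, and insert $\Pi=\Pi_{\{1,\dots,N\}}$ into these strands. No choice is involved, since a sum of isotypic projections commutes with braidings. Let $F_\Omega(z)$ be the block of this graph. We normalize the strands so that $F_\Omega=\CR(z_1,\Omega)^{-2\Delta_1}$ when $N=1$, and set $F_\Omega=1$ when $N=0$.

Given boundary points $x,x'$ and one of the two boundary arcs between them, add a strand colored $M_{2,1}$ that runs along this arc. Let $G_\Omega(x,x';z)$ be the block of the new graph, divided by the block of the added strand alone. In $\HH$ the latter is a multiple of $|x-x'|^{-2h}$.

Both $F$ and $G$ are single-valued and real-analytic. The normalized functions
\[
\widehat F=F_\Omega\prod_i\CR(z_i,\Omega)^{2\Delta_i},\qquad \widehat G=G_\Omega\prod_i\CR(z_i,\Omega)^{2\Delta_i}
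\]
are conformally invariant. Say that a configuration is \emph{$d$-separated} if the hyperbolic distances between its punctures are at least $d$. This property is inherited by subdomains.

\begin{lemma}\label{lm:FG}
Fix the labels and $d>0$.
\begin{enumerate}
\item[(a)] $\widehat F$ and $\widehat G$ are bounded on $d$-separated configurations.
\item[(b)] Suppose that a sequence of $d$-separated configurations splits into groups $I_1,\dots,I_m$, with bounded distances within the groups and diverging distances between them. Then $\widehat F(z)-\prod_\alpha\widehat F(z_{I_\alpha})\to0$.
\item[(c)] Let $\eta$ be a simple curve in $\HH$ from $\eps$ to $0$ that avoids the punctures. Let $\eta^{\rm in}$ and $\eta^{\rm out}$ be the bounded and unbounded components of $\HH\setminus\eta$, and let $I$ index the punctures in $\eta^{\rm in}$. Use the boundary arc that contains $(0,\eps)$. As $v$ tends to the terminal time,
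\begin{equation}\label{eq:W}
G_{\HH\setminus\eta[0,v]}(\eta(v),0;z)\longrightarrow W(\eta):=w_I\,F_{\eta^{\rm in}}(z_I)\,F_{\eta^{\rm out}}(z_{I^c}).
\end{equation}
\item[(d)] With the arc $(0,\eps)$, we have $G_\HH(\eps,0;z)=F_\HH(z)+O(\eps^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any sequence of $d$-separated configurations has a subsequence whose doubles converge to a stable tree of spheres. No two punctures collide in the hyperbolic metric. Hence every sphere of the tree is the double of a disk, each puncture lies on the same sphere as its mirror image, and each neck is the double of a crosscut. Span it by the product of this crosscut with $[0,1]$. In the coordinates of (B2), the conformal radii of the punctures have positive limits. The block of the added strand alone is comparable to $\prod|q_e|^h$, the product being over the necks that separate $x$ from $x'$.

(a) Split each vertical strand as $M_{r_i,1}\boxtimes M_{1,s_i}$. Since $M_{r,1}\boxtimes M_{1,s}=M_{r,s}$, the operator $\Pi$ acts only on the product of the first factors. We may therefore leave the strands $M_{1,s_i}$ vertical, and bring the strands $M_{r_i,1}$ to a common coupon and back along the same paths. The former cross no neck, and each of the latter crosses each neck an even number of times.

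So only colors $M_{r,1}$ occur in the necks, with $r$ even if the neck separates $x$ from $x'$ and $r$ odd otherwise. Their lowest weights are at least $h$ and $0$ respectively. By (B2), $\widehat F$ and $\widehat G$ are bounded along the subsequence. This proves (a). It also shows that, at a neck which does not separate $x$ from $x'$, only the color $M_{1,1}$ contributes to the limit.

(b) The groups are the sets of punctures on the different spheres. Consider a neck that separates $I$ from $I^c$. The part of the graph with color $M_{1,1}$ in this neck is a combination of juxtaposed endomorphisms of $M_I$ and $M_{I^c}$. It is determined by closing the graph with test endomorphisms $A$ and $A'$ on the two sides, because the trace pairing is nondegenerate and the other colors contribute zero to such a closure. By \eqref{eq:trace}, this part is $\Pi_I\boxtimes\Pi_{I^c}$. Repeat for the other necks and apply (B2).

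(c) Seen from a puncture in $\eta^{\rm in}$, the slit domain converges to $\eta^{\rm in}$ in the Carath\'eodory sense. A Brownian motion from this puncture can reach $\eta^{\rm out}$ only through the untraced part of $\eta$, whose diameter tends to $0$. By the Beurling estimate, the tip, the point $0$ and the punctures $z_{I^c}$ therefore merge into one boundary point. The symmetric statement holds from $\eta^{\rm out}$. So in any stable limit, one neck cuts off exactly $z_I$ and another exactly $z_{I^c}$; a neck is absent if its set is empty.

We compute the part of the graph with color $M_{1,1}$ in both necks. Close the graph with $A$, with $A'$, and with an arc joining the two marked boundary points between the necks. The added strand becomes a ring around $M_I$, so the result is
\[
d_2\,w_I\,\Tr(\Pi_IA)\,\Tr(\Pi_{I^c}A').
\]
Hence the part in question is $w_I$ times the juxtaposition of $\Pi_I$, a trivial arc and $\Pi_{I^c}$. Now (B2) gives \eqref{eq:W}.

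(d) No strand crosses the neck around $\{0,\eps\}$, so this is the last assertion of (B2).
\end{proof}

\subsection{Identification with the loop weights}

\begin{proposition}\label{prop:disk}
If $|\theta_i|\le\mu$ for all $i$, then $Z_\Omega(z)=F_\Omega(z)$.
\end{proposition}

\begin{proof}
The assumption means that $\Delta_i\le0$. By Lemma \ref{lm:FG}(a), any product of functions $F$ or $G$ over disjoint subdomains of $\Omega$ that contain all the punctures is then bounded by a constant times $\prod_i\CR(z_i,\Omega)^{-2\Delta_i}$. The constant depends only on the labels and on the separation $d$.

\step{Step 1: The mean over pinned loops.}
Let $\eta$ be a chordal $\sle_\kappa$ in $\HH$ from $\eps$ to $0$. By \eqref{eq:BPZ}, M\"obius covariance and It\^o's formula, $G_{\HH\setminus\eta[0,v]}(\eta(v),0;z)$ is a local martingale. It is bounded, so Lemma \ref{lm:FG}(c) and (d) give
\begin{equation}\label{eq:chord}
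\E[W(\eta)]-F_\HH(z)=O(\eps^2).
\end{equation}
Define $W(\ell)$ for a pinned loop by the formula in \eqref{eq:W}. The function $W$ is bounded, and it is continuous at curves that avoid the punctures.

Removing a hull of small radius $r$ at $0$ changes the uniformizing map and its derivative at the punctures by $O(r^2)$. Hence $|W-F_\HH|\le C\,\rad^2$. By (P3) and scaling, $\PP[\rad(\eta)>r]\le C(\eps/r)^\beta$. So the curves with $\rad\le r$ contribute $O(\eps^2+\eps^\beta r^{2-\beta})$ to the left-hand side of \eqref{eq:chord}. Divide by $\eps^\beta$, let $\eps\to0$, and then let $r\to0$. Since $\beta<2$, we obtain
\begin{equation}\label{eq:bubble}
\int\big(W(\ell)-F_\HH(z)\big)\,\mathfrak b(d\ell)=0 .
\end{equation}

\step{Step 2: One step of the exploration.}
Let $A_\eps$ be the union of $B_\eps$ and the filled outermost loops that meet it. Put
\[
W_\eps=\prod_{\ell\text{ outermost},\ \ell\cap B_\eps\ne\emptyset}w(\ell)F_{D_\ell}\ \prod_{\Omega'\text{ component of }\HH\setminus A_\eps}F_{\Omega'},
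\]
where each $F$ is evaluated at the punctures in its domain. Again $W_\eps$ is bounded and $|W_\eps-F_\HH|\le C\,\rad(A_\eps)^2$.

Fix $\beta'\in(\beta,2)$. By (P3), scaling and regular variation, for $2\eps\le r\le1$ we have
\[
\PP[\rad(A_\eps)>r]\le Cu(\eps/r)\le Cu(\eps)r^{-\beta'} .
\]
Hence the event $\{\rad(A_\eps)\le r\}$ contributes $O(\eps^2+u(\eps)r^{2-\beta'})$ to $\E[W_\eps-F_\HH]$, and $\eps^2=o(u(\eps))$. On the complementary event, all loops but the largest shrink to $0$, outside an event of probability $o(u(\eps))$. So (P3) and \eqref{eq:bubble} give
\begin{equation}\label{eq:step}
\E[W_\eps]=F_\HH(z)+o(u(\eps)).
\end{equation}

\step{Step 3: A maximum principle.}
We show by induction on the number of punctures that
\begin{equation}\label{eq:gen}
U_\Omega(z):=F_\Omega(z)-\E_\Omega\Big[\prod_{\ell\text{ outermost}}w(\ell)F_{D_\ell}\Big]=0 .
\end{equation}
Normalize $U$ to a conformally invariant function $\widehat U$, as for $F$. On $d$-separated configurations it is bounded, and it is continuous by bounded convergence. Let $m$ be the supremum of $|\widehat U|$ over these configurations, and suppose that $m>0$.

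We claim that $\widehat U\to0$ along any sequence that splits into at least two groups. Take a hyperbolic ball of large fixed radius around one puncture of each group. These balls are eventually disjoint. With probability close to $1$, the outermost loop around each puncture lies in the corresponding ball, and it is then also the outermost loop for the soup in that ball. These soups are independent, so the normalized expectation in \eqref{eq:gen} asymptotically factors over the groups. So does $\widehat F$, by Lemma \ref{lm:FG}(b). The claim follows from the induction hypothesis.

Thus $m$ is attained. Map a maximizing configuration to $\HH$ so that $z_1$ goes to the point $i$. Let $E_\eps$ be the event that one component $\Omega_\eps$ of $\HH\setminus A_\eps$ contains all the punctures. Then $\PP[E_\eps]\le1-u(\eps)$. Condition on the outermost loops meeting $B_\eps$. By (P1) and the induction hypothesis, the expectation in \eqref{eq:gen} equals $\E[W_\eps]-\E[U_{\Omega_\eps};E_\eps]$. By \eqref{eq:step},
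\[
U_\HH=\E[U_{\Omega_\eps};E_\eps]+o(u(\eps)).
\]
The configuration in $\Omega_\eps$ is $d$-separated and has smaller conformal radii, and $\Delta_i\le0$. Therefore $m\le(1-u(\eps))\,m+o(u(\eps))$, which is a contradiction.

\step{Step 4: Iteration.}
Apply \eqref{eq:gen} to $j$ successive generations. This writes $F_\Omega$ as the expectation of a variable which is bounded by $C^j$ and equals $X_j$ on $\{\tau\le j\}$. Lemma \ref{lm:moments}(a) and \eqref{eq:Xj} complete the proof.
\end{proof}

\subsection{Sending the boundary to infinity}

\begin{proposition}\label{prop:limit}
Let $N\ge2$ and $k\ge0$. Suppose that $|\theta_i|<\mu$ and $s_i\ge k+3$ for all $i$, and that $|\sigma|\le\mu$. Then $R^{2\Delta(\sigma)}F_{R\D}(z)\to J_k(z)$ as $R\to\infty$.
\end{proposition}

\begin{proof}
In Steps 1--3 the labels are arbitrary, and we write $\sigma_k$ for the quantity $\sigma$ of \eqref{eq:sigma}.

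\step{Step 1: Expansion and fusion.}
Apply (B2) to the neck along the boundary circle, with $q=R^{-2}$. It gives a finite sum
\begin{equation}\label{eq:Ck}
F_{R\D}(z)=\sum_{k\ge0}R^{-2\Delta(\sigma_k)}\big(C_k(z)+o(1)\big).
\end{equation}
Let $\mathcal B_k$ be the space of blocks with the given colors at the punctures and the color of angle $\sigma_k$ at $\infty$. Then $C_k$ is a nonzero multiple of $\sum_bB_b(z)B^b(\bar z)$, a sum over dual bases of $\mathcal B_k$ and of its mirror image. For $N=1$ we have $C_0=1$.

Now decompose the strands of $z_1$ and $z_2$ into simple summands, above and below $\Pi$. Only the summands with first label $r_1+r_2-1$ survive, and they have angles $\theta_{\{1,2\}}+2\pi j$. On each of them $\Pi$ acts as the corresponding operator for $N-1$ punctures, up to a factor that depends only on $r_1$ and $r_2$. By (B2), as $z_1\to z_2$,
\begin{equation}\label{eq:OPE}
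C_k(z)=\sum_{j=0}^kC_j(z_1,z_2)\big(C_{k-j}(z^{(j)})+o(1)\big).
\end{equation}
Here $z^{(j)}$ is the configuration in which $z_1,z_2$ are merged into one puncture of angle $\theta_{\{1,2\}}+2\pi j$. The coefficient does not depend on the other punctures, so the case $N=2$ identifies it as $C_j(z_1,z_2)$. It is a constant times $|z_1-z_2|^{2\Delta(\theta_{\{1,2\}}+2\pi j)-2\Delta_1-2\Delta_2}$.

\step{Step 2: $C_k$ is a constant multiple of $J_k$.}
Assume that all $s_i>k$, and that $\mathcal I_k$ converges. By (B3), both $C_k$ and $\mathcal I_k$ are single-valued elements of $\mathcal B_k\otimes\overline{\mathcal B_k}$, and $C_k$ is a nondegenerate tensor. So $\mathcal I_k=(A\otimes1)C_k$ for an operator $A$ that commutes with the monodromy. We show that $A$ is scalar.

Each bracketing of the punctures gives a basis of $\mathcal B_k$, indexed by the intermediate colors. These blocks are independent functions, since their leading monomials are distinct and nonzero. The full twists around the brackets are diagonal in this basis. Their joint spectrum is simple, because $\Delta_{r,s}-\Delta_{r,s'}$ is irrational for $s\ne s'$. Hence $A$ is diagonal in every such basis.

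For the bracketing $(\cdots((12)3)\cdots)$, the basis is indexed by $(j_2,\dots,j_N)$ with sum $k$, where $j_i$ is the index $j$ of \eqref{eq:fusion} used when $z_i$ is added. Rebracket so that $z_i$ and $z_{i+1}$ are fused first. With the other indices fixed, the vector with $j_i=0$ has a nonzero coordinate on each vector of the new basis. Indeed, up to nonzero factors these coordinates are quantum $6j$-symbols with one maximal triad. Racah's formula for such a symbol is a single ratio of quantum factorials \cite{KL}, which is nonzero for irrational $t$. So the eigenvalue of $A$ is unchanged when $j_i$ and $j_{i+1}$ vary with their sum fixed. Therefore $A$ is scalar.

We denote the constant $C_k/J_k$ by $Q_k(a_1,\dots,a_N)$.

\step{Step 3: Two punctures.}
In $\D$, put a puncture of angle $\pi x$ at $0$, and a puncture of label $(2,1)$ at $\zeta$. Write $\widehat F=f(\rho)$ with $\rho=|\zeta|^2$. Equation \eqref{eq:BPZ} becomes a hypergeometric equation, with exponents $(\pm x+1-t)/2$ at $0$ and at $\infty$, and exponents $0$ and $2t-1$ at $1$. The projector selects the sign $+$ at $0$, and $f(1)=1$ by Lemma \ref{lm:FG}(b). So $f$ is a multiple of $\rho^{(x+1-t)/2}\,{}_2F_1(1-t+x,1-t;1+x;\rho)$. Gauss's formula gives
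\[
C_0(0,1)=\frac{\Gamma(t)\Gamma(t+x)}{\Gamma(2t-1)\Gamma(1+x)}=\frac{\omega(\theta_{2,1})\,\omega(\pi x)}{\omega(\pi x+\pi t)}=J_0(0,1).
\]

If the puncture at $\zeta$ has label $(1,2)$, the equation is the same with $(t,x)$ replaced by $(1/t,-x/t)$. Now $\Pi$ is the identity, so no strand crosses a neck between the two punctures. Hence $f$ is the solution which is holomorphic at $1$ with $f(1)=1$. The connection formula gives $C_0(0,1)=K(x)$ and $C_1(0,1)=K(-x)$, where
\[
K(x)=\frac{\Gamma(2-\frac2t)\,\Gamma(\frac xt)}{\Gamma(1-\frac1t)\,\Gamma(1-\frac1t+\frac xt)}
=\frac{\omega(\theta_{1,2})\,\omega(\pi x)}{\omega(\pi x-\pi)}=J_0(0,1).
\]
For $-1<x<0$, the complex beta integral is
\[
\mathcal I_1(0,1)=\pi\,\gamma(1-\tfrac1t)\,\gamma(\tfrac{1+x}t)\,\gamma(-\tfrac xt),\qquad\gamma(y)=\frac{\Gamma(y)}{\Gamma(1-y)}.
\]
We also have
\[
\omega(\theta_{1,2})=\frac{t\,\Gamma(2-\frac2t)}{\Gamma(1-\frac1t)},\qquad
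\frac{\omega(\pi x)}{\omega(\pi x+\pi)}=\frac{t\,\Gamma(1+\frac xt)}{\Gamma(\frac{1+x}t)} .
\]
Multiplying these three expressions by $\lambda$ gives $J_1(0,1)=K(-x)$. In summary,
\begin{equation}\label{eq:Q}
Q_0(\pi t,a)=Q_0(-\pi,a)=1,\qquad Q_1(-\pi,a)=1\ \text{ if }-\pi<\mu+a<0 .
\end{equation}

By \eqref{eq:OPE} with $k=0$, we have $Q_0(a,b)Q_0(a+b,c)=Q_0(a,b,c)=Q_0(b,c)Q_0(a,b+c)$. The charges of all labels are sums of copies of $\pi t$ and $-\pi$. Hence $Q_0=1$ for two punctures, and then for any number of punctures.

\step{Step 4: The screened constants.}
Let $\theta=\theta_{\{1,2\}}$, which is never equal to $-\pi$. Put $j=0$ if $\theta>-\pi$, and $j=1$ if $-3\pi<\theta<-\pi$. This $j$ is the unique minimizer of $\Delta(\theta+2\pi j)$ over $j\ge0$, so it gives the dominant term of \eqref{eq:OPE} when $j\le k$.

By the power counting of Section \ref{sec:cft}, the same $j$ dominates $\mathcal I_k$. That is, as $z_1\to z_2$, exactly $j$ screening variables stay at the scale of $|z_1-z_2|$ and the others stay at scale $1$. Thus $\mathcal I_k(z)\sim\binom kj\mathcal I_j(z_1,z_2)\,\mathcal I_{k-j}(z^{(j)})$, and so $J_k(z)\sim J_j(z_1,z_2)J_{k-j}(z^{(j)})$. Whenever Step 2 applies to all terms, we get
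\begin{equation}\label{eq:merge}
Q_k(a_1,a_2,a_3,\dots)=Q_j(a_1,a_2)\,Q_{k-j}(a_1+a_2+2\pi j,a_3,\dots).
\end{equation}

Next suppose that $\theta_1>-\pi$, $-\pi<a_2<0$, $\theta_1+a_2<-\pi$ and $s_1,s_2\ge3$. Then $Q_1(a_1,a_2)=1$. To see this, consider the three charges $-\pi$, $a_1+\pi$ and $a_2$. Merging the first two or the last two has $j=0$ in both cases. So $Q_1(a_1,a_2)=Q_1(-\pi,a_1+a_2+\pi)$, which is $1$ by \eqref{eq:Q}.

Finally take labels as in the proposition, so that all $a_i\in(-\pi,0)$. Merge the punctures one at a time into the first, using \eqref{eq:merge}. The angle of the merged puncture stays in $(-\pi,\pi)$, and its second label stays at least $k+3$. Each step produces a factor $Q_j=1$. The final angle is $\sigma$, so exactly $k$ steps have $j=1$. Hence $C_k=J_k$. Since $|\sigma|<\pi$, the $k$-th term dominates \eqref{eq:Ck}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

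Fix $k$ and the punctures, with $z_1=0$. We let $\kappa\in(\frac83,4]$ and the angles vary, with $|\mathrm{Re}\,\theta_i|<\frac\pi2$, and we allow any real $\sigma\in[-\mu,\mu]$. A loop around all the punctures then has weight $\cos\sigma/\cos\mu$, and $\Delta(\sigma)\le0$. All bounds below are locally uniform in these parameters.

\step{Step 1: A renewal formula.}
Let $L_0=8\max|z_i|$. By Koebe's theorem, a domain with $\CR(0,\Omega)\ge L_0$ contains the disk of radius $2\max|z_i|$. For such a domain put
\[
\psi(\Omega)=\E_\Omega[X;\ R_1^1<L_0],
\]
and put $\psi=0$ otherwise.

On the event $\{R_1^1<L_0\}$, the outermost loop around $0$ passes within distance $L_0$ of $0$, and the other outermost loops do not surround $0$. By the Koebe distortion theorem, the punctures inside any outermost loop are then $d$-separated, with $d$ independent of $\Omega$. Apply Lemma \ref{lm:moments}(a) from the second generation on, together with Lemma \ref{lm:moments}(b). This gives $\E_\Omega[Y^p;R_1^1<L_0]\le C$ for some $p>1$, with $Y$ as in \eqref{eq:Y}. By \eqref{eq:SSW}, the probability of the event decays as a power of $\CR(0,\Omega)$. H\"older's inequality yields some $\delta>0$ such that
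\begin{equation}\label{eq:psi}
|\psi(\Omega)|\le C\,\E_\Omega[Y;R_1^1<L_0]\le C\,\CR(0,\Omega)^{-\delta}.
\end{equation}

In $R\D$ with $R\ge L_0$, the interior of the $j$-th loop around $0$ is $\Omega_j=R\,g_1\circ\dots\circ g_j(\D)$, where the $g_l$ are independent copies of $g$. Decompose according to the last $j$ with $\CR(0,\Omega_j)\ge L_0$:
\begin{equation}\label{eq:last}
Z_{R\D}(z)=\sum_{j\ge0}\Big(\frac{\cos\sigma}{\cos\mu}\Big)^j\,\E[\psi(\Omega_j)].
\end{equation}
Tilt the law of each $g_l$ by $\frac{\cos\sigma}{\cos\mu}\,g_l'(0)^{-2\Delta(\sigma)}$, which has mean one by \eqref{eq:SSW}. Denote the new expectation by $\widetilde\E$. Write $g_1\circ\dots\circ g_j=e^{-S_j}f_j$ with $f_j'(0)=1$, and put $L_j=Re^{-S_j}$. Then $S_j$ is a random walk with positive steps of mean $\widetilde m<\infty$, and
\[
R^{2\Delta(\sigma)}Z_{R\D}(z)=\sum_{j\ge0}\widetilde\E\big[L_j^{2\Delta(\sigma)}\psi(L_jf_j(\D))\big].
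\]

The map $f_j$ has the law of $e^{S_j}g_j\circ\dots\circ g_1$. By the distortion theorem, the latter is within $O(e^{-S_j})$ of a limit $f_\infty$ on compact subsets of $\D$, with a deterministic constant. For a normalized univalent map $f$, define
\[
\Psi(f)=\int_{L_0}^\infty L^{2\Delta(\sigma)}\,\psi(Lf(\D))\,\frac{dL}L .
\]
By \eqref{eq:psi}, $\Psi$ is bounded. It is continuous in $f$. Indeed, after mapping $Lf(\D)$ to $\D$, the positions of the punctures and the derivatives there depend continuously on $f$, and Lemma \ref{lm:cont} and the $L^p$ bound apply.

Now put $R=L_0e^v$ and average over $v\in[0,T]$. In the $j$-th term we obtain the integral defining $\Psi(f_j)$, truncated at $L=L_0e^{T-S_j}$. By \eqref{eq:psi}, removing the truncation for all $j$ with $S_j\le T$ costs $O(1)$ in total. The number of these $j$, divided by $T$, tends to $1/\widetilde m$ in $L^1$. Therefore
\begin{equation}\label{eq:Sigma}
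\Sigma(z):=\lim_{T\to\infty}\frac1T\int_0^TR^{2\Delta(\sigma)}Z_{R\D}(z)\,dv=\frac{\widetilde\E[\Psi(f_\infty)]}{\widetilde m}.
\end{equation}

\step{Step 2: Regularity in the parameters.}
For fixed $\kappa$ and $\sigma$, the tilted law does not depend on the angles, and $X$ is holomorphic in them. By \eqref{eq:psi} and \eqref{eq:Sigma}, $\Sigma$ is holomorphic in the angles on each hyperplane $\{\sigma=\text{const}\}$.

Next let the angles converge, with $\kappa$ fixed or $\kappa_m\uparrow\kappa$. By Lemma \ref{lm:cont} and \eqref{eq:SSW}, the tilted law of $g$ and the mean $\widetilde m$ converge. So does the law of $f_\infty$, by the approximation above. The functions $\Psi$ converge along convergent sequences of maps, again by Lemma \ref{lm:cont} and the $L^p$ bound. Hence $\Sigma$ converges.

The function $J_k$ has the same two properties, by the power counting of Section \ref{sec:cft}.

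\step{Step 3: Identification.}
Let $\kappa<4$ be irrational. Adding punctures of charge $0$ changes neither $J_k$ nor, by \eqref{eq:Xj}, $\Sigma$. So we may assume that $2\mu N>2\mu+2\pi k$. Then, for each $\sigma\in(-\mu,\mu)$, the corresponding hyperplane meets the cube $(-\mu,\mu)^N$ of angles.

The angles $\theta_{r,s}$ with $s\ge k+3$ are dense in $\mathbb R$. For such angles in the cube, Propositions \ref{prop:disk} and \ref{prop:limit} give $\Sigma=J_k$. By continuity, this holds at all points of the cube with $|\sigma|<\mu$. By analytic continuation in each hyperplane, it holds for all angles in $(-\frac\pi2,\frac\pi2)^N$ with $|\sigma|<\mu$. By continuity, it holds for $\sigma=\pm\mu$.

For an arbitrary $\kappa\in(\frac83,4]$, take irrational $\kappa_m\uparrow\kappa$ and adjust $\theta_1$ so that $\sigma=\pm\mu$ all along the sequence. Step 2 gives $\Sigma=J_k$ in the limit.

\step{Step 4: The whole plane.}
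Let $\sigma=\pm\mu$. Then $\Delta(\sigma)=0$, and the loops around all the punctures have weight $1$. Apply the decomposition \eqref{eq:last} to a power of $Y$, with generations counted from the last loop around $0$ of conformal radius at least $L_0$. By \eqref{eq:psi}, this variable is bounded in $L^p$ uniformly in $R$, for some $p>1$. Hence so is $X$.

By (P4), $X$ converges in law as $R\to\infty$ to its whole-plane version. So the latter is integrable and $Z_{R\D}(z)\to\E[X]$. Comparing with \eqref{eq:Sigma}, we conclude that $\E[X]=\Sigma(z)=J_k(z)$. \qed

\section{Proof of Corollary \ref{cor:wick}}\label{sec:wick}

Take the $2m$ points as punctures, with charge $b_j$ at $x_j$ and $-b_j$ at $y_j$. For a puncture $p$, let $a_p$ be its charge and put $R_p=\CR(p,\ell_p)$. By Step 4 above, the variables $\log R_p$ have all moments and $\PP[R_p\le\eps]$ decays as a power of $\eps$. The number of loops that surround at least two punctures, and have conformal radius less than $L_0$ at the first puncture, also has all moments. These bounds justify the limits and differentiations below.

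If a loop surrounds a total charge $a$, its weight $\cos(\mu+a)/\cos\mu$ is the mean of $e^{ia\xi_\ell}$ over its orientation. Define
\[
H(p)=\sum_{\ell}\xi_\ell+\frac{i\mu}{\pi^2t}\log R_p,
\]
where the sum is over $\ell_p$ and the loops surrounding it. Only differences of $H$ will appear. Since $2\Delta(\mu+a)=(a^2+2\mu a)/(2\pi^2t)$, formula \eqref{eq:neutral} reads
\[
\E\Big[e^{i\sum_jb_j(H(x_j)-H(y_j))}\prod_pR_p^{-a_p^2/(2\pi^2t)}\Big]
=\prod_p\omega(\mu+a_p)\prod_{\{p,p'\}}|p-p'|^{\frac\kappa{4\pi^2}a_pa_{p'}} .
\]

Apply $\partial_{b_1}\cdots\partial_{b_m}$ at $b=0$. Factors of the form $1+O(b_j^2)$ do not contribute, and $\omega(\mu+b_j)\omega(\mu-b_j)$ is of this form. What remains on the right is $\exp(-\sum_{j<l}b_jb_l\mathcal G_{jl})$, where $\mathcal G_{jl}$ is the factor attached to $\{j,l\}$ in the corollary. Hence
\begin{equation}\label{eq:wickH}
\E\Big[\prod_{j=1}^m\big(H(x_j)-H(y_j)\big)\Big]=\sum_{\text{pairings}}\ \prod_{\{j,l\}}\mathcal G_{jl}.
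\end{equation}

It remains to replace $H$ by $\mathbf h_\eps$. The event that some $R_p\le\eps$ has polynomially small probability, while the number of loops involved in the product has moments that are polynomial in $\log(1/\eps)$. So this event can be discarded.

On its complement, condition on the loops $\ell_p$ and everything outside them. The ensembles inside the $\ell_p$ are independent, and each enters the product linearly, in a single factor. We may therefore replace the contribution of each by its conditional mean. An orientation has mean $i\tan\mu$. By \eqref{eq:SSW},
\[
m_0:=\E[-\log g'(0)]=\frac{\pi^2t\tan\mu}{\mu},
\]
which is read as $\pi^2$ when $\mu=0$. By the renewal theorem, the conditional mean of the contribution inside $\ell_p$ is
\[
i\tan\mu\,\Big(\frac{\log(R_p/\eps)}{m_0}+C_0+o(1)\Big),
\]
with a bounded error term and a constant $C_0$ that depends only on $\kappa$. The terms in $\log\eps$ and $C_0$ cancel between $x_j$ and $y_j$, and $\tan\mu/m_0=\mu/(\pi^2t)$. By dominated convergence, the expectation in the corollary tends to the left-hand side of \eqref{eq:wickH}. \qed

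\end{document}
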